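\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{set}[thm]{Setting}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbs}{\mathbb{S}}
\newcommand{\bbh}{\mathbb{H}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
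\DeclareMathOperator{\rk}{rank}

\title[Nonexistence of CR Yamabe Minimizers]{Positive Scalar Curvature on Nonintegrable Subbundles:\\ Nonexistence of CR Yamabe Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed cooriented contact three-manifold carries CR structures whose CR Yamabe functional has no minimizer. Their CR Yamabe constant is exactly that of the standard sphere, and they include a $C^2$-open, $C^0$-dense set of compatible CR structures. Cheng, Malchiodi and Yang had found this phenomenon on Rossi spheres close to the standard one. The proof uses a partial Weitzenb\"ock formula, resembling Chen's for foliations, in an adiabatic limit on nonintegrable subbundles, where a bracket term survives and increases the scalar curvature. We show that this increase yields a sharp Sobolev inequality at all scales. The construction also gives metrics of positive scalar curvature on all nowhere integrable subbundles, of any rank and corank.
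\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the solution of the Yamabe problem, completed by Schoen \cite{sch}, the Yamabe functional of a closed Riemannian manifold always has a minimizer, and only the conformal class of the round sphere has the largest possible Yamabe constant. This paper concerns the CR version of these statements in dimension three.

Let $M$ be a closed connected three-manifold with a contact form $\theta$, and put $F=\ker\theta$. A complex structure $J$ on $F$ is a \emph{compatible CR structure} if $g=\di\theta(\cdot,J\cdot)$ is positive definite on $F$. Denote its Webster scalar curvature by $W$. The \emph{CR Yamabe constant} is
\begin{equation}\label{yam}
\caly(M,J)=\inf_{0\ne u\in C^\infty(M)}\frac{\int_M\big(4|\di u|_g^2+Wu^2\big)}{\|u\|_4^2},
\end{equation}
where $\di u$ is restricted to $F$ and the measure is $\theta\wedge\di\theta$. Jerison and Lee \cite{jl87} proved that $\caly(M,J)\le 4\pi$, which is the value for the standard sphere $\bbs^3$, and that a minimizer exists when the inequality is strict. Their minimization problem leads to the following question.

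\begin{prob}[cf.\ \cite{jl87}, {\cite[\S1]{st}}]\label{prob}
On which closed contact three-manifolds is the infimum \eqref{yam} attained for every compatible CR structure? In particular, does $\caly(M,J)=4\pi$ force $M$ to be diffeomorphic to $\bbs^3$?
\end{prob}

Critical points always exist, by Gamara \cite{gam}. For minimizers, the following is known.

\begin{thm}[\cite{cmy17,tak,cmy23}]\label{known}
\leavevmode
\begin{enumerate}
\item If $(M,J)$ is embeddable, then the infimum \eqref{yam} is attained.
\item A nonstandard Rossi sphere sufficiently close to the standard sphere has $\caly=4\pi$, and the infimum is not attained.
\end{enumerate}
\end{thm}

Part (1) combines the positive mass theorem of Cheng, Malchiodi and Yang \cite{cmy17} with Takeuchi's theorem on the CR Paneitz operator \cite{tak}. Part (2) is the main result of \cite{cmy23}. See \cite{cheng} for a recent account, \cite{cch,die} for connected sums, and \cite{aph,ht} for related work on the CR Yamabe flow and on nonembeddable tori. To our knowledge, no example without a minimizer was known on a manifold other than $\bbs^3$.

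Our main theorem settles Problem \ref{prob}: there is no such contact manifold, and the equality $\caly=4\pi$ places no restriction on $(M,F)$.

\begin{thm}\label{main}
Let $M$ be a closed connected three-manifold with a contact form $\theta$. There is a set of smooth compatible CR structures, open in the $C^2$ topology and dense in the $C^0$ topology, each of which satisfies, for some $c>0$,
\begin{equation}\label{sharp}
\int_M\big(4|\di u|_g^2+Wu^2\big)\ \ge\ 4\pi\|u\|_4^2+c\|u\|_1^2\qquad\text{for all } u\in C^\infty(M).
\end{equation}
\end{thm}

By density, \eqref{sharp} holds for all functions of finite energy. Together with the upper bound of Jerison and Lee, it gives

\begin{cor}\label{cor}
Every closed cooriented contact three-manifold, tight or overtwisted, has a compatible CR structure $J$ such that $\caly(M,J)=4\pi$ and the infimum \eqref{yam} is not attained.
\end{cor}

The construction behind Theorem \ref{main} works for any splitting $TM=F\oplus F^\perp$, in any dimension. A metric $g$ on $F$ has a scalar curvature $k_g$, defined in \eqref{kdef}. It is the leafwise scalar curvature when $F$ is integrable, and it equals $2W$ in the situation above. We call $x\in M$ a \emph{point of integrability} if $[X,Y]_x\in F_x$ for all $X,Y\in\Gamma(F)$.

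\begin{thm}\label{general}
Let $M$ be a closed manifold with $TM=F\oplus F^\perp$ and $\rk F\ge2$. Then $F$ has a metric with $k_g>0$ on $M$ if and only if it has a metric with $k_g>0$ at all points of integrability. In particular, such a metric exists if $F$ has no point of integrability.
\end{thm}

\subsubsection*{(I) Theorem \ref{main} is an endpoint statement}
A CR structure with $\caly<4\pi$ has a minimizer, however close $\caly$ is to $4\pi$. So Corollary \ref{cor} cannot be obtained by approximation: it requires an inequality with no loss in the constant, valid for functions concentrating at any scale. The constant $4\pi$ in \eqref{sharp} cannot be raised. In general $C^0$-density cannot be replaced by $C^2$-density, because $\caly<4\pi$ is a $C^2$-open condition.

\subsubsection*{(II) From foliations to nonintegrable subbundles}
Positive leafwise scalar curvature is obstructed by the theorems of Connes \cite{connes} and Zhang \cite{zhang}. Chen \cite{chen} obtained a sharp quantitative version. His idea is to sum the Weitzenb\"ock formula over the directions of $F$ only, to remove the remainder terms by an adiabatic limit, and to extract the exact coefficient with a Penrose operator along $F$; see \cite[Prop.~4.2, Lem.~4.3, Thm.~4.11]{chen}. One of his remainder terms contains the transverse component of $[e_i,e_j]$, and it vanishes for foliations.

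We use a similar partial formula for variations of the metric in place of spinors, and we scale so that the bracket term is the only remainder that survives. On suitable tensors in the image of the Penrose operator it makes the second variation of the scalar curvature positive (Proposition \ref{penrose}). Theorem \ref{general} follows. It shows that integrability is essential in \cite{connes,zhang,chen}.

For Theorem \ref{main} we perturb $g$ with amplitude $\beta$ at the single length scale $\beta$. A standard bubble of size $r$ then gains energy of order $r^2\log\frac1{r+\beta}$. All the losses are $O(r^2)$, once the perturbation has been put in normal form at the center of the bubble. The logarithm, which is special to dimension three, decides the inequality.

Several ideas are borrowed. Afeltra, Cheng, Malchiodi and Yang \cite{acmy} found that on $\bbs^3$ the sign of the second variation of the total Webster curvature depends on embeddability. Local modification of scalar curvature goes back to Lohkamp \cite{loh}, who lowers it in the Riemannian case. Our wave packets are modelled on Donaldson's \cite{don}. Inequality \eqref{sharp} is in the spirit of Hebey and Vaugon \cite{hv}, and its proof uses the Bianchi--Egnell inequality \cite{be} in the form due to Loiudice \cite{loi}.

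\subsubsection*{(III) What remains open}
The CR structures in Theorem \ref{main} are nonembeddable, by Theorem \ref{known}\,(1). We do not give a criterion deciding whether a given nonembeddable structure has a minimizer. For instance, our method says nothing about Rossi spheres far from the standard one.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{s2} defines $k_g$ and computes its variation. Section \ref{s3} proves the Weitzenb\"ock-type formula for the limit model. In Section \ref{s4} we transplant the model to $M$ and prove Theorem \ref{general}. Section \ref{s5} establishes the sharp Sobolev inequality and Theorem \ref{main}.

\section{Scalar Curvature of a Subbundle}\label{s2}

We recall Schouten's curvature of a subbundle and derive an exact formula for changes of the metric that preserve the volume density. Repeated indices are summed.

\begin{set}\label{setting}
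Let $M$ be an $n$-manifold with $TM=F\oplus F^\perp$ and $q=\rk F\ge2$. Write $p,p^\perp$ for the two projections, and let $g=\langle\cdot,\cdot\rangle$ be a metric on $F$.
\end{set}

The Koszul formula, with $p[X,Y]$ in place of $[X,Y]$, defines the unique partial connection $\nabla\colon\Gamma(F)\times\Gamma(F)\to\Gamma(F)$ that preserves $g$ and satisfies $\nabla_XY-\nabla_YX=p[X,Y]$. For $X,Y,Z\in\Gamma(F)$, the expression
\begin{equation}\label{schouten}
\mathcal R(X,Y)Z=\nabla_X\nabla_YZ-\nabla_Y\nabla_XZ-\nabla_{p[X,Y]}Z-p\big[p^\perp[X,Y],Z\big]
\end{equation}
is tensorial. We put
\begin{equation}\label{kdef}
\Ric(Y,Z)=\tr\big(X\mapsto\mathcal R(X,Y)Z\big),\qquad k_g=\tr_g\Ric .
\end{equation}
All tensors below are tensors on $F$, and $\nabla$ differentiates only along $F$. We write $\dv V=\nabla_iV^i$ and $\dv^2h=\nabla_i\nabla_jh^{ij}$.

\begin{rmk}
Let $\{e_i\}_{i=1}^q$ be an orthonormal frame of $F$. For the metric $g\oplus\varepsilon^{-2}g^{F^\perp}$, the Gauss equation shows that the sum of the sectional curvatures of the planes $e_i\wedge e_j$, $i\neq j$, is
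\[
k_g-\frac{3}{4\varepsilon^2}\sum_{i,j}\big|p^\perp[e_i,e_j]\big|^2+O(\varepsilon^2).
\]
So $k_g$ is the constant term in the adiabatic expansion of the partial sum in \cite[Prop.~4.4]{chen}. We will not need this fact.
\end{rmk}

\begin{exam}\label{contact}
Let $n=3$, let $F=\ker\theta$ be a contact structure, and let $F^\perp$ be spanned by the Reeb field $T$. Compatible CR structures correspond bijectively to the metrics on $F$ with area form $\di\theta|_F$, which we also call compatible. The Tanaka--Webster connection agrees with $\nabla$ along $F$, and along $T$ it differs from $[T,\cdot]$ by a symmetric endomorphism of $F$. This endomorphism does not contribute to \eqref{kdef}, since it is contracted with the skew form $\di\theta$. Hence $k_g=2W$.
\end{exam}

\begin{lem}\label{variation}
In Setting \ref{setting}, let $g'$ be a metric on $F$ with $\det_gg'=1$. Put $\sigma=(g')^{-1}$ and $\Theta^l_{ij}=\frac12\sigma^{lr}(\nabla_ig'_{jr}+\nabla_jg'_{ir}-\nabla_rg'_{ij})$. Then
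\begin{equation}\label{exact}
k_{g'}=\sigma^{jl}\Ric_{jl}-\dv^2\sigma+\sigma^{jl}\Theta^i_{jr}\Theta^r_{il}.
\end{equation}
\end{lem}
\begin{proof}
The partial connection of $g'$ is $\nabla+\Theta$, and $\Theta^i_{ij}=\frac12\nabla_j\log\det_gg'=0$. The last term of \eqref{schouten} does not involve the metric. Therefore
\[
\Ric'_{jl}=\Ric_{jl}+\nabla_i\Theta^i_{jl}-\Theta^i_{jr}\Theta^r_{il}.
\]
Since $\nabla+\Theta$ preserves $\sigma$, we have $\nabla_i\sigma^{jl}=-\Theta^j_{ir}\sigma^{rl}-\Theta^l_{ir}\sigma^{jr}$. This gives $\sigma^{jl}\Theta^i_{jl}=-\nabla_j\sigma^{ij}$, and then $\sigma^{jl}\nabla_i\Theta^i_{jl}=-\dv^2\sigma+2\sigma^{jl}\Theta^i_{jr}\Theta^r_{il}$. Formula \eqref{exact} follows.
\end{proof}

Suppose that $M$ is closed and $g'=g(e^h\cdot,\cdot)$, where $h$ is symmetric and trace-free with $|\nabla^jh|=O(\beta^{1-j})$ for $j=0,1,2$. Expanding \eqref{exact} in an orthonormal frame as $\beta\to0$, we find
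\begin{gather}
k_{g'}=k_g+\dv^2h+\mathfrak q(h)+O(\beta),\label{expand}\\
\mathfrak q(h)=-\tfrac12\dv^2(h^2)-\tfrac14|\nabla h|^2+\tfrac12\nabla_ih_{jl}\nabla_jh_{il}.\label{qdef}
\end{gather}
No derivatives have been commuted so far.

\section{A Weitzenb\"ock-Type Formula for the Limit Model}\label{s3}

In Section \ref{s31} we determine the sign of $\mathfrak q$ on certain tensors in the kernel of $\dv^2$. In Section \ref{s32} we invert $\dv^2$ by a differential operator, which lets us make these tensors compactly supported.

\subsection{The Bracket Term and the Penrose Operator}\label{s31}

\begin{set}\label{model}
Let $\omega\ne0$ be a real skew $q\times q$ matrix, and let $\Omega=-\ii\omega$. On $\bbr^q$, put
\[
D_j=\frac{\partial}{\partial y_j}+\frac{\ii}{2}\,\omega_{jl}\,y_l,\qquad\text{so that}\qquad D_j^*=-D_j,\quad [D_i,D_j]=\Omega_{ij}.
\]
For a Schwartz function $H$ with values in complex symmetric trace-free matrices, put $(\dv H)_l=D_jH_{jl}$, $\dv^2H=D_iD_jH_{ij}$ and
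\[
\calq(H)=\int\Big(-\tfrac14|DH|^2+\tfrac12D_iH_{jl}\,\overline{D_jH_{il}}\Big).
\]
\end{set}

Two integrations by parts give the Weitzenb\"ock-type formula
\begin{equation}\label{weitz}
\calq(H)=-\tfrac14\|DH\|_2^2+\tfrac12\|\dv H\|_2^2+\tfrac12\int\Omega_{ij}H_{jl}\overline{H_{il}}.
\end{equation}
The last term is the bracket term.

\begin{prop}\label{penrose}
In Setting \ref{model}, assume that $\omega$ is nondegenerate, and let $\mu$ be the largest eigenvalue of the Hermitian matrix $\Omega$. Then there is $H\ne0$ with
\[
\dv^2H=0\qquad\text{and}\qquad\calq(H)\ge\frac\mu4\|H\|_2^2.
\]
\end{prop}
\begin{proof}
Let $\mu=\mu_1\ge\dots\ge\mu_{q/2}>0$ be the positive eigenvalues of $\Omega$, with orthonormal eigenvectors $v_\alpha$. Then $\bar v_\alpha$ has eigenvalue $-\mu_\alpha$, so $\sum_jv_{\alpha,j}v_{\gamma,j}=0$ for all $\alpha,\gamma$. Put $m_1=\sum\mu_\alpha$, $m_2=\sum\mu_\alpha^2$ and $D_v=v_jD_j$. We have
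\[
[D_{\bar v_\alpha},D_{v_\gamma}]=\mu_\alpha\delta_{\alpha\gamma},\qquad \sum_jD_j^2=2\sum_\alpha D_{\bar v_\alpha}D_{v_\alpha}-m_1 .
\]
Let $f_0$ be the positive multiple of $\exp(-\frac14\langle|\Omega|y,y\rangle)$ with $\|f_0\|_2=1$. It is annihilated by every $D_{v_\alpha}$. The functions $f_\alpha=D_{\bar v_\alpha}f_0$ are therefore orthogonal, and
\[
D_{v_\gamma}f_\alpha=-\mu_\alpha\delta_{\alpha\gamma}f_0,\qquad\|f_\alpha\|_2^2=\mu_\alpha,\qquad-\sum_jD_j^2f_\alpha=(m_1+2\mu_\alpha)f_\alpha .
\]
The vector field $V=f_0v_1$ is divergence-free. We let $H$ be its image under the Penrose (conformal Killing) operator:
\[
H=(D_iV_j+D_jV_i)_{i,j}=\sum_\alpha f_\alpha\,(v_\alpha\otimes v_1+v_1\otimes v_\alpha).
\]
Then $H$ is trace-free and $\dv H=-(m_1+\mu)V$, so $\dv^2H=0$. Since $|v_\alpha\otimes v_1+v_1\otimes v_\alpha|^2=2(1+\delta_{\alpha1})$, we obtain
\begin{gather*}
\|H\|_2^2=2(m_1+\mu),\qquad\|DH\|_2^2=2m_1^2+4m_2+2\mu m_1+4\mu^2,\\
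\|\dv H\|_2^2=(m_1+\mu)^2,\qquad\int\Omega_{ij}H_{jl}\overline{H_{il}}=m_2+\mu m_1+2\mu^2 .
\end{gather*}
By \eqref{weitz} and $m_2\le\mu m_1$,
\[
\calq(H)=\tfrac12\big(2\mu m_1+\mu^2-m_2\big)\ge\tfrac12\mu(m_1+\mu).\qedhere
\]
\end{proof}

\subsection{A Differential Right Inverse}\label{s32}

\begin{lem}\label{inverse}
Let $D_1,D_2$ be operators whose commutator $[D_1,D_2]=b$ is a nonzero scalar. Put $P_1=D_1^2-D_2^2$, $P_2=D_1D_2+D_2D_1$ and $P_3=D_1^2+D_2^2$. Let $\calt f$ be the symmetric trace-free matrix whose only nonzero entries are
\begin{equation}\label{tdef}
\begin{aligned}
(\calt f)_{11}=-(\calt f)_{22}&=\frac1{3b^2}\Big(\frac{P_2P_3}{4b}-P_1\Big)f,\\
(\calt f)_{12}=(\calt f)_{21}&=-\frac1{3b^2}\Big(\frac{P_1P_3}{4b}+P_2\Big)f .
\end{aligned}
\end{equation}
Then $D_iD_j(\calt f)_{ij}=f$.
\end{lem}
\begin{proof}
From $[D_1,P_2]=2bD_1$ and $[D_2,P_2]=-2bD_2$ we get $[P_1,P_2]=4bP_3$. We also get $4D_1^2D_2^2=(P_2+b)(P_2+3b)$ and $4D_2^2D_1^2=(P_2-b)(P_2-3b)$, whence $P_3^2-P_1^2=P_2^2+3b^2$. Thus
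\[
D_iD_j(\calt f)_{ij}=P_1(\calt f)_{11}+P_2(\calt f)_{12}=\frac{P_3^2-P_1^2-P_2^2}{3b^2}f=f.\qedhere
\]
\end{proof}

\begin{cor}\label{profile}
In Setting \ref{model}, there is a compactly supported $H$ with $\dv^2H=0$ and $\calq(H)>0$.
\end{cor}
\begin{proof}
Write $y=(y',y'')\in(\ker\omega)^\perp\oplus\ker\omega$, and let $d=\dim\ker\omega$. Let $H_0(y')$ be given by Proposition \ref{penrose} on $(\ker\omega)^\perp$, regarded as a $q\times q$ matrix. Choose a real $\varphi\in C_c^\infty(\bbr^q)$ with $\int\varphi(0,y'')^2\di y''=1$, meaning $\varphi(0)=1$ if $d=0$. Put $H_L=L^{-d/2}\varphi(y/L)H_0(y')$.

When we apply a product of the $D_j$ to $H_L$, every term in which $\varphi$ is differentiated has $L^2$-norm $O(1/L)$. Hence $\calq(H_L)\to\calq(H_0)>0$ as $L\to\infty$, while $\dv^2H_L$ tends to zero in $L^2$ with all its $D$-derivatives. After renumbering we have $\omega_{12}\ne0$. By Lemma \ref{inverse}, $H=H_L-\calt\dv^2H_L$ has the required properties for large $L$.
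\end{proof}

\section{The Adiabatic Limit and Positive Scalar Curvature}\label{s4}

We work in Setting \ref{setting} with $M$ closed. Section \ref{s41} describes the limit in which the operators $D_j$ appear. Section \ref{s42} constructs the perturbed metrics.

\subsection{Families Oscillating Transversally to $F$}\label{s41}

Fix a real $1$-form $\zeta$ on $M$ that vanishes on $F$, and let $M_\zeta$ be the open set where $\di\zeta|_F\ne0$. For $\lambda\in\bbr$ and a vector field $Z$ on $M$, put
\[
\partial^\lambda_Z=\beta Z-\ii\lambda\beta^{-1}\zeta(Z).
\]
Let $\cals_\lambda$ be the space of families $f=(f_\beta)$ of smooth complex functions such that $\partial^\lambda_{Z_1}\cdots\partial^\lambda_{Z_j}f_\beta$ is bounded uniformly in small $\beta>0$, for every $j\ge0$ and all $Z_1,\dots,Z_j$. We call $\lambda$ the \emph{frequency}. The same notation is used for tensors, componentwise. Clearly
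\[
\cals_\lambda\cals_{\lambda'}\subset\cals_{\lambda+\lambda'},\qquad\overline{\cals_\lambda}=\cals_{-\lambda},\qquad C^\infty(M)\subset\cals_0 .
\]
For $X,Y\in\Gamma(F)$, the operator $\beta X=\partial^\lambda_X$ preserves $\cals_\lambda$, and
\begin{equation}\label{bracket}
[\beta X,\beta Y]=-\ii\lambda\,\di\zeta(X,Y)+\beta\,\partial^\lambda_{[X,Y]} .
\end{equation}
Modulo $\beta\cals_\lambda$, the operator $\beta X$ commutes with fixed smooth functions, and $\beta\nabla_X$ acts on components as $\beta X$. So the connection terms disappear as $\beta\to0$, whereas the bracket term remains.

\begin{lem}\label{solve}
Let $\lambda\ne0$, and let $f\in\cals_\lambda$ be supported in a fixed compact subset of $M_\zeta$. Then there is a symmetric trace-free tensor $H\in\cals_\lambda$ with $\beta^2\dv^2H-f\in\beta\cals_\lambda$.
\end{lem}
\begin{proof}
By a partition of unity we may assume that $f$ is supported in the domain of an orthonormal frame of $F$ with $\di\zeta(e_1,e_2)\ne0$. Define $H$ by \eqref{tdef}, with $D_j=\beta e_j$ and $b=-\ii\lambda\,\di\zeta(e_1,e_2)$. By \eqref{bracket}, the computation of Lemma \ref{inverse} is valid modulo $\beta\cals_\lambda$.
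\end{proof}

\subsection{Wave Packets and Proof of Theorem \ref{general}}\label{s42}

The next definition lists the estimates needed in Section \ref{s5}.

\begin{defn}\label{pert}
A metric $g'$ on $F$ is an \emph{$(A,\beta)$-perturbation} of $g$ if $\det_gg'=1$,
\begin{equation}\label{h1}
|\nabla^j(g'-g)|\le A\beta^{1-j}\quad(j=0,1,2),\qquad|k_{g'}|\le A,
\end{equation}
and there is $V\in\Gamma(F)$ with
\begin{equation}\label{h2}
|V|\le A\beta,\qquad\big|\dv^2\big((g')^{-1}\big)-\dv V\big|\le A\beta .
\end{equation}
\end{defn}

\begin{prop}\label{construct}
Let $K\subset M_\zeta$ be compact, and let $\Lambda,\varepsilon>0$. There is $A$ such that, for every sufficiently small $\beta>0$, some $(A,\beta)$-perturbation $g'$ of $g$ satisfies
\[
k_{g'}\ge k_g-\varepsilon\ \text{ on }M,\qquad k_{g'}\ge\Lambda\ \text{ on }K.
\]
\end{prop}
\begin{proof}
{\bf Step 1:} We construct a single packet. Near $x_0\in K$ choose an orthonormal frame $\{e_j\}_{j=1}^q$ of $F$ with $\di\zeta(e_1,e_2)\ne0$, and coordinates $x\in\bbr^n$ with $e_j=\partial/\partial x_j$ at $x_0$. For a point $a$ near $x_0$, put
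\[
\Phi_a(x)=\int_0^1\zeta_{a+s(x-a)}(x-a)\,\di s .
\]
The homotopy formula gives $\di\Phi_a-\zeta=-\frac12\di\zeta_a(x-a,\cdot)+O(|x-a|^2)$. Write $y=(x-a)/\beta$. It follows that for $f\in C_c^\infty(\bbr^n)$ the family $e^{\ii\lambda\Phi_a/\beta^2}f(y)$ belongs to $\cals_\lambda$, with bounds uniform in $a$. Modulo $\beta\cals_\lambda$, the operator $\beta e_j$ acts on its profile $f$ by
\[
D^{a,\lambda}_j=e_j(a)\cdot\frac{\partial}{\partial y}+\frac{\ii\lambda}{2}\,\di\zeta_a\big(e_j(a),y\big).
\]
These operators have the scalar commutators $-\ii\lambda\,\di\zeta_a(e_i,e_j)$.

Let $\omega_{jl}$, $1\le j,l\le n$, be the components of $\di\zeta_{x_0}$. Take $H$ from Corollary \ref{profile} for the block $j,l\le q$, take $0\ne\varphi\in C_c^\infty(\bbr^{n-q})$, and put
\[
\widehat H(y)=\exp\Big(-\frac{\ii}2\sum_{j\le q<l}\omega_{jl}y_jy_l\Big)\,H(y_1,\dots,y_q)\,\varphi(y_{q+1},\dots,y_n).
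\]
The exponential factor conjugates $D_j^{x_0,1}$ to the operator $D_j$ of Setting \ref{model}. Define
\[
H^{a,\lambda}=\widehat H-\calt\dv^2\widehat H,
\]
where $\calt$ and $\dv^2$ are formed with $D^{a,\lambda}$. This profile is annihilated by $\dv^2$. It depends smoothly on $(a,\lambda)$, is supported in a fixed ball $\{|y|\le L\}$, and equals $\widehat H$ for $(a,\lambda)=(x_0,1)$. With $H=H^{a,\lambda}$, $D=D^{a,\lambda}$ and $\partial_j=e_j(a)\cdot\partial/\partial y$, put
\[
\varpi^{a,\lambda}=-\tfrac12|DH|^2+D_iH_{jl}\overline{D_jH_{il}}-\partial_i\partial_j\operatorname{Re}\big(H_{il}\overline{H_{lj}}\big),\qquad I(a)=\int_{\bbr^n}\varpi^{a,1}.
\]
The function $\varpi^{a,\lambda}$ is real, and $I(x_0)>0$ by Corollary \ref{profile}. We shrink the chart so that $I>0$ on it.

Cover $K$ by finitely many such charts, indexed by $\gamma$. Choose real functions $\chi_\gamma$ with compact support in them such that
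\begin{equation}\label{amp}
k_g+\sum_\gamma\chi_\gamma^2I_\gamma\ge\Lambda+\varepsilon\quad\text{on }K .
\end{equation}

{\bf Step 2:} We superpose the packets. Let $N$ be a large integer, and let $N'>2LN$ be an integer, where $L$ serves for all the charts. In the chart $\gamma$ we use the centers $a\in(\beta/N)\mathbb Z^n$. The \emph{color} of $a$ is the pair consisting of $\gamma$ and the class of $Na/\beta$ modulo $N'$. There are finitely many colors $\nu$, independently of $\beta$. Assign to them distinct frequencies $\lambda_\nu\in[1,1+1/N]$, and put
\[
G_\nu(x)=N^{-n/2}\sum_{a\text{ of color }\nu}\chi_\gamma(a)\,e^{\ii\lambda_\nu\Phi_a(x)/\beta^2}H^{a,\lambda_\nu}\Big(\frac{x-a}\beta\Big).
\]
The summands have disjoint supports. By Step 1, $G_\nu\in\cals_{\lambda_\nu}$ and $\beta^2\dv^2G_\nu\in\beta\cals_{\lambda_\nu}$. Let
\[
h'=\beta\sum_\nu\big(G_\nu+\overline{G_\nu}\big).
\]
Then $\dv^2h'$ is a finite sum of elements of the spaces $\cals_{\pm\lambda_\nu}$. Expand $\mathfrak q(h')$ bilinearly. Its terms lie in the spaces $\cals_{\pm\lambda_\nu\pm\lambda_{\nu'}}$, and the frequency is zero only when $G_\nu$ is paired with $\overline{G_\nu}$. By \eqref{qdef} and Step 1, the terms of frequency zero add up to
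\begin{equation}\label{riemann}
\sum_\gamma\sum_aN^{-n}\chi_\gamma(a)^2\,\varpi_\gamma^{a,\lambda(a)}\Big(\frac{x-a}\beta\Big)+O(\beta),
\end{equation}
where $\lambda(a)$ is the frequency assigned to $a$.

At each $x$, only $O(N^n)$ summands in \eqref{riemann} are nonzero. Replacing $\chi_\gamma(a)^2\varpi_\gamma^{a,\lambda(a)}$ by $\chi_\gamma(x)^2\varpi_\gamma^{x,1}$ causes an error $O(\beta+1/N)$. What is left is a Riemann sum of mesh $1/N$, equal to $\sum_\gamma\chi_\gamma^2I_\gamma+O(1/N)$. The constants in these two errors do not depend on $N$. Fix $N$ so large that the $O(1/N)$ terms are at most $\varepsilon/2$ in total. Then
\begin{equation}\label{almost}
\Big|\dv^2h'+\mathfrak q(h')-\sum_\gamma\chi_\gamma^2I_\gamma-f\Big|\le\frac\varepsilon2+O(\beta).
\end{equation}
Here $f$ is real, and it is a finite sum of families of nonzero frequency supported in a fixed compact subset of $M_\zeta$.

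{\bf Step 3:} We remove $f$. Apply Lemma \ref{solve} to its summands, multiply by $-\beta^2$ and take the real part. This gives a real symmetric trace-free tensor $h''$ with $|\nabla^jh''|=O(\beta^{2-j})$ and $\dv^2h''=-f+O(\beta)$. Put $h=h'+h''$ and $g'=g(e^h\cdot,\cdot)$. Since $\mathfrak q(h)=\mathfrak q(h')+O(\beta)$, formulas \eqref{expand} and \eqref{almost} give, for small $\beta$,
\[
\Big|k_{g'}-k_g-\sum_\gamma\chi_\gamma^2I_\gamma\Big|\le\varepsilon .
\]
With \eqref{amp}, this proves the two lower bounds. The estimates \eqref{h1} are now clear.

For \eqref{h2}, write $e^{-h}=1-h'+E$. Then $|\nabla E|=O(\beta)$, so $\dv^2E$ is the divergence of a vector field of size $O(\beta)$. The function $\dv^2h'$ is a sum of families of nonzero frequency. By Lemma \ref{solve} it equals $\beta^2\dv^2H+O(\beta)$ for a real tensor $H$ with $|\nabla H|=O(\beta^{-1})$. This proves \eqref{h2}.
\end{proof}

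\begin{proof}[Proof of Theorem \ref{general}]
Only sufficiency needs proof. The set of points of integrability is compact, so there is $\Lambda>0$ such that $\{k_g\le\Lambda\}$ is disjoint from it. Every point of $\{k_g\le\Lambda\}$ then lies in $M_\zeta$ for some $\zeta$. Cover $\{k_g\le\Lambda\}$ by compact sets $K_j\subset M_{\zeta_j}$, $1\le j\le m$. Apply Proposition \ref{construct} to $K_1,\dots,K_m$ in turn, with $\varepsilon=\Lambda/(2m)$, each time to the metric just obtained. The final metric has scalar curvature at least $\Lambda/2$.
\end{proof}

\section{A Sharp Sobolev Inequality on Contact Three-Manifolds}\label{s5}

From now on $M$ is closed and connected, $(M,\theta)$ is as in Example \ref{contact}, and $g$ is a compatible metric. Every $(A,\beta)$-perturbation $g'$ of $g$ is again compatible. Put
\[
E_{g'}(u)=\int_M\big(8|\di u|_{g'}^2+k_{g'}u^2\big),
\]
which is twice the numerator in \eqref{yam}. The main result of this section is

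\begin{thm}\label{criterion}
There is $\Lambda$, depending only on $(M,\theta,g)$, with the following property. For every $A$ there are $\beta_0,c>0$ such that each $(A,\beta)$-perturbation $g'$ of $g$ with $\beta<\beta_0$ and $k_{g'}\ge\Lambda$ satisfies
\begin{equation}\label{goal}
E_{g'}(u)\ge8\pi\|u\|_4^2+c\|u\|_1^2\qquad\text{for all }u\in C^\infty(M).
\end{equation}
\end{thm}

\noindent{\bf Notation Conventions.} The positive constants $C_0,c_0$ depend only on $(M,\theta,g)$, while $C$ may also depend on $A$. Their values may change from line to line. The number $\beta$ is always small in terms of $(M,\theta,g)$ and $A$.

\subsection{Bubbles on the Heisenberg Group}

Let $\bbh=\bbr^2\times\bbr$, with points $z=(x,t)$, and put
\[
\theta_0=\di t+\tfrac12(x_1\di x_2-x_2\di x_1),\qquad X_1=\partial_{x_1}+\tfrac{x_2}2\partial_t,\qquad X_2=\partial_{x_2}-\tfrac{x_1}2\partial_t .
\]
We use the group law for which $X_1,X_2$ are left invariant. Let $g_0$ be the metric making them orthonormal, and write $Xw=(X_1w,X_2w)$. Let $|z|$ be the Carnot--Carath\'eodory distance from $0$ to $z$; it is comparable to $|x|+|t|^{1/2}$. Closed balls are denoted by $B(z_0,r)$, and $B(r)=B(0,r)$. Their volume is a constant times $r^4$.

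The \emph{bubble} $U_{z_0,r}$ is the left translate by $z_0$ of
\[
U_{0,r}(x,t)=r\big((r^2+|x|^2)^2+16t^2\big)^{-1/2}.
\]
We quote the sharp Sobolev inequality of Jerison and Lee, together with its stability, which is due to Loiudice.

\begin{thm}[\cite{jl88,loi}]\label{stability}
In the completion of $C_c^\infty(\bbh)$ for the norm $\|Xw\|_2$, one has $\|Xw\|_2^2\ge\pi\|w\|_4^2$, with equality exactly for the multiples of bubbles. Moreover, there is $c_*>0$ such that for every $w$ there are $a\in\bbr$ and a bubble $U$ with
\begin{equation}\label{be}
8\|Xw\|_2^2-8\pi\|w\|_4^2\ge c_*\|X(w-aU)\|_2^2 .
\end{equation}
\end{thm}

\begin{lem}\label{critical}
For every bubble $U$, the symmetric part of the matrix $8X_iU\,X_jU-X_iX_j(U^2)$ is a multiple of the identity.
\end{lem}
\begin{proof}
The matrix equals $U^4X_iX_j(U^{-2})$, so we must show that $\bar Z^2(U^{-2})=0$ for $\bar Z=X_1+\ii X_2$. We may take $U=U_{0,1}$. Then $U^{-2}=f\bar f$ with $f=1+|x|^2-4\ii t$. The claim follows from $\bar Zf=0$, $\bar Z\bar f=4(x_1+\ii x_2)$ and $\bar Z(x_1+\ii x_2)=0$.
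\end{proof}

\subsection{Charts Adapted to the Perturbation}

In the frame $X_1,X_2$, a compatible metric on an open subset of $\bbh$ is a symmetric matrix of determinant one.

\begin{lem}\label{gauge}
Let $g_1$ be a compatible metric near $0\in\bbh$, with $g_1(0)=I$ and $|Xg_1(0)|\le A_1$. For every $\tau>0$ that is small in terms of $A_1$, there is a diffeomorphism $\Psi$ of $\bbh$ with the following properties.
\begin{enumerate}
\item $\Psi$ preserves $\theta_0$, fixes $0$, and is the identity on $\{|x|\ge\tau\}$.
\item The matrix $D\Psi$ of its differential on $\ker\theta_0$ satisfies $|X^j(D\Psi-I)|\le C(A_1)\tau^{1-j}$ for $j=0,1,2$.
\item $\Psi^*g_1=I$ and $X(\Psi^*g_1)=0$ at $0$.
\end{enumerate}
\end{lem}
\begin{proof}
For a homogeneous cubic polynomial $P(x)$, put $\xi_P=(\partial_2P,-\partial_1P)$. The map $P\mapsto D\xi_P+(D\xi_P)^{\mathsf T}$ takes values in the linear functions from $\bbr^2$ to the symmetric trace-free matrices. It is injective, because the plane has no nonzero quadratic Killing field. Both spaces have dimension four. Since $X_ig_1(0)$ is trace-free, we can choose $P$ with $D\xi_P+(D\xi_P)^{\mathsf T}=-x_iX_ig_1(0)$.

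Let $P_\tau(x)=\varphi(x/\tau)P(x)$, where $\varphi$ is supported in the unit disc and equals $1$ near $0$. The vector field $(\partial_2P_\tau)X_1-(\partial_1P_\tau)X_2-P_\tau\partial_t$ preserves $\theta_0$. Its time-one map $\Psi$ satisfies (1) and covers a diffeomorphism $\Psi_0$ of $\bbr^2$, with $D\Psi=D\Psi_0$. In the variable $x/\tau$, the field generating $\Psi_0$ is $O(\tau)$ in every $C^j$-norm, which gives (2). Finally, $\Psi_0(x)=x+\xi_P(x)+O(|x|^3)$ near $0$, which gives (3).
\end{proof}

By a \emph{chart} we mean an embedding of a ball of $\bbh$ into $M$ that pulls $\theta$ back to $\theta_0$. Charts preserve the measure.

\begin{lem}\label{chart}
There are $\rho_0>0$ and $\Lambda_1\ge1$, depending only on $(M,\theta,g)$, with the following property. For every $o\in M$ and every $(A,\beta)$-perturbation $g'$, there is a chart on $B(\rho_0)$, centered at $o$, in which the inverse matrix $\sigma$ of $g'$ satisfies
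\begin{gather}
|\sigma-I|\le C_0|z|^2+C\min\{\beta,|z|^2/\beta\},\label{c1}\\
|X_iX_j\sigma^{ij}+k_{g'}|\le C|z|^2/\beta^2,\label{c2}\\
X_iX_j\sigma^{ij}=X_i\widehat V^i+f_1+f_2.\label{c3}
\end{gather}
Here $|\widehat V|\le C\beta$, $|f_1|\le\Lambda_1-1$, $|f_2|\le C$, and $f_2=0$ on $\{|x|\ge\beta\}$.
\end{lem}
\begin{proof}
Start from a finite Darboux atlas. Compose with a left translation, with an element of $\mathrm{SL}(2,\bbr)$ acting on $x$, and with the map of Lemma \ref{gauge} for a fixed $\tau$. We obtain a chart of uniform size centered at $o$, in which
\begin{equation}\label{normal}
g(0)=I,\qquad Xg(0)=0,\qquad|X^2g|\le C_0 .
\end{equation}
Next compose with an element $I+O(\beta)$ of $\mathrm{SL}(2,\bbr)$ so that $g'(0)=I$. The last two conditions in \eqref{normal} persist. Let $\widehat\sigma$ be the inverse matrix of $g'$ in this chart. By \eqref{h1},
\[
|\widehat\sigma-I|\le C_0|z|^2+C\beta,\qquad|X\widehat\sigma|\le C,\qquad|X^2\widehat\sigma|\le C/\beta .
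\]
We have $X_j(\widehat\sigma-g^{-1})^{ij}=\nabla_j\widehat\sigma^{ij}+O(\beta)$. Also $\dv V=X_iV^i$ for every $V\in\Gamma(F)$, because $\det g=1$. So \eqref{h2} gives
\begin{equation}\label{hat}
X_iX_j\widehat\sigma^{ij}=X_i\widehat V^i+f_1,\qquad|\widehat V|\le C\beta,\qquad|f_1|\le C_0+C\beta\le\Lambda_1-1
\end{equation}
for a suitable $\Lambda_1$ independent of $A$.

Finally, apply Lemma \ref{gauge} to $g'$ with $\tau=\beta$, and let $\sigma$ be the inverse matrix of $g'$ in the resulting chart. The map $\Psi$ is $2$-bi-Lipschitz, so $\sigma$ satisfies the three bounds displayed for $\widehat\sigma$. In addition $\sigma(0)=I$ and $X\sigma(0)=0$. Integration along horizontal geodesics from $0$ gives $|X\sigma|\le C|z|/\beta$ and $|\sigma-I|\le C|z|^2/\beta$. This proves \eqref{c1}.

Lemma \ref{variation}, with the flat background $g_0$, gives $|X_iX_j\sigma^{ij}+k_{g'}|\le C|X\sigma|^2$, and hence \eqref{c2}. The same formula holds in the previous chart. Since $|k_{g'}|\le A$, both $X_iX_j\sigma^{ij}$ and $X_iX_j\widehat\sigma^{ij}$ are bounded by $C$. Their difference $f_2$ vanishes on $\{|x|\ge\beta\}$, so \eqref{hat} implies \eqref{c3}.
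\end{proof}

We now fix three constants. Choose $R\ge1$ such that $B(z_0,Rr)$ carries at least $9/10$ of $\int U_{z_0,r}^4$. Choose $0<\varepsilon_1\le\min\{1/10,c_*/16\}$ so small that, in Theorem \ref{stability},
\begin{equation}\label{close}
\|w\|_4^4\ge1-\varepsilon_1\ \text{ and }\ 8\|Xw\|_2^2\le\frac{8\pi+\varepsilon_1}{1-\varepsilon_1}\quad\Longrightarrow\quad\|w-aU\|_4\le\frac1{100}.
\end{equation}
By \eqref{c1}, choose $\rho\le\min\{1,\rho_0\}/20$, depending only on $(M,\theta,g)$, such that $|\sigma-I|\le\varepsilon_1$ on $B(20\rho)$ for small $\beta$. The Carnot--Carath\'eodory distances of $g$ and $g_0$ then agree on $B(2\rho)$ up to a factor $2$.

\subsection{The Estimate Near a Bubble}

Choose cutoff functions $\psi,\eta$ on $\bbh$ with values in $[0,1]$, as follows. The function $\psi$ equals $1$ on $B(\rho)$ and is supported in $B(2\rho)$. The function $\eta$ equals $1$ on $B(\beta)$, is supported in $B(2\beta)$, and has $|X\eta|\le C_0/\beta$. In a chart from Lemma \ref{chart}, put
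\[
\kappa=\eta\,k_{g'}+(\psi-\eta)\Lambda_1 .
\]
Thus $\kappa$ is the true curvature below the scale $\beta$, and is independent of $A$ above the scale $2\beta$.

\begin{prop}\label{local}
There is $r_0>0$, depending only on $(M,\theta,g)$, with the following property. Assume $k_{g'}\ge0$. Let $w$ be smooth and supported in $B(\rho)$, and suppose that \eqref{be} holds with $a\ne0$ and $U=U_{z_0,r}$, where $r\le r_0$ and $|z_0|\le9Rr$. Then
\begin{equation}\label{localineq}
\int\big(8\sigma^{ij}X_iw\,X_jw+\kappa w^2\big)\ge8\pi\|w\|_4^2+c_0\|w\|_1^2 .
\end{equation}
\end{prop}
\begin{proof}
By homogeneity we take $a=1$. Write $w=U+v$ and $s=\sigma-I$, and put
\[
\calb(w_1,w_2)=\int\big(8\psi s^{ij}X_iw_1X_jw_2+\kappa w_1w_2\big).
\]
By \eqref{be}, the left-hand side of \eqref{localineq} is at least
\begin{equation}\label{split}
8\pi\|w\|_4^2+c_*\|Xv\|_2^2+\calb(v,v)+2\calb(U,v)+\calb(U,U).
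\end{equation}
We assume $r,\beta\le1/10$, and we put
\[
\varrho=r+|z|,\qquad m=\min\{r,\beta\},\qquad G=r^2\log\frac1{r+\beta}.
\]
Since $|z_0|\le9Rr$, we have $U\ge c_0r\varrho^{-2}$ and $|X^jU|\le C_0r\varrho^{-2-j}$ for $j=0,1,2$.

{\bf Step 1:} We estimate the terms containing $v$. The integral of $\min\{\beta^2,|z|^4/\beta^2\}\,r^2\varrho^{-6}$ over $\bbh$ is at most $C_0r^2$, because $\varrho\ge|z|$. It is also at most $C_0\beta^2$, because $\int r^2\varrho^{-6}\le C_0$. Hence \eqref{c1} gives
\begin{equation}\label{s2int}
\int\psi|s|^2r^2\varrho^{-6}\le C_0r^2+Cm^2 .
\end{equation}
The $L^{4/3}$-norm of $U$ on $B(\tau)$ is at most $C_0r\tau$, so $\|\kappa U\|_{4/3}\le C_0r+Cr\beta\le C_0r+Cm$. By the H\"older and Sobolev inequalities,
\[
|\calb(U,v)|\le(C_0r+Cm)\|Xv\|_2 .
\]
Since $\kappa\ge0$ and $8|s|\le c_*/2$ on $B(2\rho)$, we also have $\calb(v,v)\ge-\frac{c_*}2\|Xv\|_2^2$. Therefore
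\begin{equation}\label{vterms}
c_*\|Xv\|_2^2+\calb(v,v)+2\calb(U,v)\ge\frac{c_*}4\|Xv\|_2^2-C_0r^2-Cm^2 .
\end{equation}

{\bf Step 2:} We estimate $\calb(U,U)$. Since $\det\sigma=1$, we have $|\tr s|=|\det s|\le|s|^2$. By Lemma \ref{critical} and \eqref{s2int}, we may replace $8\psi s^{ij}X_iUX_jU$ by $\psi s^{ij}X_iX_j(U^2)$, with an error at most $C_0r^2+Cm^2$ in the integral. We may then move $\psi$ inside the derivatives with an error at most $C_0r^2$, because $X\psi=0$ on $B(\rho)$. Integrating by parts twice, we obtain
\[
\calb(U,U)\ge\int\big(\psi X_iX_j\sigma^{ij}+\kappa\big)U^2-C_0r^2-Cm^2 .
\]
By \eqref{c3}, the integral is $I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\int\eta\,\big(X_iX_j\sigma^{ij}+k_{g'}\big)U^2,& I_2&=\int(\psi-\eta)f_2U^2,\\
I_3&=-\int\widehat V^iX_i\big((\psi-\eta)U^2\big),& I_4&=\int(\psi-\eta)(f_1+\Lambda_1)U^2 .
\end{align*}
For $I_1$ we use \eqref{c2}, with $\varrho\ge|z|$ if $r\le\beta$ and $\varrho\ge r$ otherwise:
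\[
|I_1|\le C\int_{B(2\beta)}\frac{|z|^2}{\beta^2}\,\frac{r^2}{\varrho^4}\le Cm^2 .
\]
The integrand of $I_2$ is supported in $\{|x|\le\beta,\ |z|\ge\beta\}$, where $\varrho^2\ge c_0((r+\beta)^2+|t|)$. So
\[
|I_2|\le Cr^2\beta^2\int_\bbr\frac{\di t}{((r+\beta)^2+|t|)^2}\le\frac{Cr^2\beta^2}{(r+\beta)^2}\le Cm^2 .
\]
The derivative in $I_3$ vanishes on $B(\beta)$ and is bounded by $C_0r^2\varrho^{-4}|z|^{-1}$. So
\[
|I_3|\le C\beta r^2\int_\beta^\infty\frac{\tau^2\,\di\tau}{(r+\tau)^4}\le\frac{C\beta r^2}{r+\beta}\le Crm .
\]
Since $f_1+\Lambda_1\ge1$, the last term gives the logarithmic gain
\[
I_4\ge c_0r^2\int_{2(r+\beta)\le|z|\le\rho}|z|^{-4}\ge c_0G-C_0r^2 .
\]

{\bf Step 3:} By \eqref{vterms} and Step 2, the quantity \eqref{split} is at least
\[
8\pi\|w\|_4^2+\frac{c_*}4\|Xv\|_2^2+c_0G-C_0r^2-Crm .
\]
Choose $r_0\le1/10$, independent of $A$, such that $C_0r^2\le c_0G/4$ whenever $r,\beta\le r_0$. Treating the cases $r\ge\sqrt\beta$ and $r\le\sqrt\beta$ separately, we see that
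\[
\frac{rm}G\le\max\Big\{\sqrt\beta,\ \Big(\log\frac1{2\sqrt\beta}\Big)^{-1}\Big\}.
\]
Thus $Crm\le c_0G/4$ for small $\beta$, uniformly in $r$. Finally, $G\ge r^2$ and
\[
\|w\|_1\le\int_{B(\rho)}(U+|v|)\le C_0\big(r+\|Xv\|_2\big).
\]
This proves \eqref{localineq}.
\end{proof}

\subsection{Concentration and Proof of Theorem \ref{main}}

Use small charts satisfying \eqref{normal}, a partition $\sum\chi_j^2=1$, and the inequality $\|u\|_4^2\le\sum\|\chi_ju\|_4^2$. Theorem \ref{stability} then gives, for each $\varepsilon>0$, a constant $B_\varepsilon$ such that
\begin{equation}\label{aubin}
(8\pi-\varepsilon)\|u\|_4^2\le\int_M\big(8|\di u|_g^2+B_\varepsilon u^2\big).
\end{equation}
Let $B_g(o,\delta)$ denote the closed Carnot--Carath\'eodory balls of $g$. The next lemma is the usual concentration argument of Lions \cite{lions}.

\begin{lem}\label{conc}
For each $\delta>0$ there are $\varepsilon_2,\Lambda_2>0$ with the following property. If $\|u\|_4=1$ and $\int_M(8|\di u|_g^2+\Lambda_2u^2)\le8\pi+2\varepsilon_2$, then some ball of radius $\delta$ carries at least $1-\delta$ of $\int u^4$.
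\end{lem}
\begin{proof}
Otherwise there is a sequence of counterexamples with $\|u_j\|_2\to0$ and $\limsup\int8|\di u_j|_g^2\le8\pi$. Pass to weak limits $\nu$ and $\mu$ of the measures with densities $u_j^4$ and $8|\di u_j|_g^2$. Applying \eqref{aubin} to $\varphi u_j$, we get $8\pi(\int\varphi^4\di\nu)^{1/2}\le\int\varphi^2\di\mu$ for every smooth $\varphi$. Hence $8\pi\nu(S)^{1/2}\le\mu(S)$ for every Borel set $S$, and so $\nu(S)^{1/2}+\nu(M\setminus S)^{1/2}\le1$. The probability measure $\nu$ is therefore a Dirac mass, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
{\bf Step 1:} We choose the constants. Fix smooth functions $\chi,\chi'\ge0$ on $\bbh$ with $\chi^2+\chi'^2=1$, such that $\chi=1$ on $B(\rho/2)$ and $\chi$ is supported in $B(\rho)$. Put $C_1=\sup(|X\chi|^2+|X\chi'|^2)$. By \eqref{aubin} and \eqref{h1} there is $c_1>0$, independent of $A$, such that
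\begin{equation}\label{sob}
\int_M\big(8|\di u|_{g'}^2+u^2\big)\ge c_1\|u\|_4^2
\end{equation}
for small $\beta$. Let $C_2$ be the absolute constant in \eqref{rsmall} below. Choose $\delta>0$ with
\[
\delta\le\varepsilon_1,\qquad12\delta<\rho,\qquad C_2\delta\le r_0,\qquad16\pi\sqrt\delta\le c_1/2 .
\]
Take $\varepsilon_2\le\varepsilon_1$ and $\Lambda_2$ from Lemma \ref{conc}, and put $\Lambda=\max\{\Lambda_2,\Lambda_1+16C_1\}$. None of these constants depends on $A$.

Let $g'$ be as in the theorem, and let $\|u\|_4=1$. If $E_{g'}(u)>8\pi+\varepsilon_2$, then \eqref{goal} holds with a small $c$ by H\"older's inequality. So assume $E_{g'}(u)\le8\pi+\varepsilon_2$. For small $\beta$, Lemma \ref{conc} then applies to $u$.

{\bf Step 2:} We localize. Among the balls that carry at least $1/2$ of $\int u^4$, let $B_g(o,r')$ have the least radius. Then $r'\le\delta$, and this ball meets the ball given by Lemma \ref{conc}. So $B_g(o,3\delta)$ carries at least $1-\delta$. In the chart of Lemma \ref{chart} centered at $o$, we conclude that
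\begin{equation}\label{tail}
\int_{M\setminus B(\rho/2)}u^4\le\delta .
\end{equation}
Transfer $\chi,\chi'$ to $M$, extending them by $0$ and $1$. Put $w=\chi u$, $w'=\chi'u$ and $\tilde k=k_{g'}-8(|\di\chi|_{g'}^2+|\di\chi'|_{g'}^2)$. Then
\[
E_{g'}(u)=\int_M\big(8|\di w|_{g'}^2+\tilde kw^2\big)+\int_M\big(8|\di w'|_{g'}^2+\tilde kw'^2\big).
\]
We have $\tilde k\ge\Lambda_1\ge1$ everywhere, and $\tilde k=k_{g'}$ on $B(2\beta)$. Thus $\tilde k\ge\kappa$ on $B(\rho)$, and \eqref{sob} gives
\begin{equation}\label{ims}
E_{g'}(u)\ge\int\big(8\sigma^{ij}X_iw\,X_jw+\kappa w^2\big)+c_1\|w'\|_4^2 .
\end{equation}

{\bf Step 3:} We locate the bubble. By \eqref{tail} and \eqref{ims}, the function $w$ satisfies the hypotheses of \eqref{close}. So \eqref{be} holds with $U=U_{z_0,r}$ and $\|w-aU\|_4\le1/100$. In particular $a\ne0$.

By the choice of $R$, the set $B(z_0,Rr)\cap B(\rho)$ carries more than $1/2$ of $\int u^4$. Its $g$-diameter is at most $4Rr$, so $r'\le4Rr$ by minimality. It also meets $B_g(o,r')\subset B(2r')$. Hence
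\[
|z_0|\le Rr+2r'\le9Rr .
\]
Next, $\int_{B(2\delta)}w^4\ge1/2$, so the $L^4$-norm of $aU$ on $B(2\delta)$ is at least $1/2$. Since $U\le1/r$ and $\|aU\|_4\le2$, there is an absolute constant $C_2$ with
\begin{equation}\label{rsmall}
r\le C_2\delta\le r_0 .
\end{equation}
So Proposition \ref{local} applies to $w$.

Finally, $1-\chi^4\le2\chi'^2$. By \eqref{tail} and the Cauchy--Schwarz inequality,
\[
\|w\|_4^2\ge\|w\|_4^4\ge1-2\int_Mu^2w'^2\ge1-2\sqrt\delta\,\|w'\|_4^2 .
\]
Combining this with \eqref{localineq} and \eqref{ims}, we obtain
\[
E_{g'}(u)\ge8\pi+c_0\|w\|_1^2+\frac{c_1}2\|w'\|_4^2 .
\]
Since $|u|\le|w|+|w'|$, inequality \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g$ be any compatible metric, and take $\Lambda$ from Theorem \ref{criterion}. Apply Proposition \ref{construct} with $\zeta=\theta$, $K=M$ and $\Lambda+1$ in place of $\Lambda$. We obtain $A$ and, for every small $\beta$, an $(A,\beta)$-perturbation $g_\beta$ with $k_{g_\beta}\ge\Lambda+1$.

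Every compatible metric sufficiently $C^2$-close to $g_\beta$ is an $(A+1,\beta)$-perturbation of $g$, with the same vector field $V$, and has scalar curvature at least $\Lambda$. If $\beta$ is small, all these metrics satisfy \eqref{goal}, which gives \eqref{sharp} by Example \ref{contact}. So $g_\beta$ lies in the $C^2$-interior of the set of structures satisfying \eqref{sharp}. Since $g_\beta\to g$ uniformly and $g$ was arbitrary, this interior is $C^0$-dense.
\end{proof}

\end{document}
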